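\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\bP{\mathbb P}
\def\cJ{\mathcal J}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\def\al{\alpha}
\def\be{\beta}
\def\de{\delta}
\def\ep{\epsilon}
\def\ga{\gamma}
\def\la{\lambda}
\def\om{\omega}
\def\si{\sigma}
\def\Si{\Sigma}
\def\Th{\Theta}
\def\lra{\longrightarrow}
\def\dist{\textnormal{dist}}
\def\vd{\textnormal{vdim}}
\def\rk{\textnormal{rk}\,}

\begin{document}

\title{A Sharp Persistence Theorem for\\ Pseudo-Holomorphic Curves of Unbounded Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
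\noindent
We ask which holomorphic curves survive all small deformations of the almost complex structure, if curves are compared through their normalized currents of integration. We show that every algebraic curve in $\bP^2$ or $\bP^3$ does, however obstructed it is, and that the size of the permitted deformation is independent of the degree and genus. In $\bP^n$ with $n\ge4$, the surviving curves are nowhere dense. A smooth curve with semistable normal bundle in a rationally connected manifold of dimension at least three survives if and only if its virtual dimension is nonnegative. The obstruction behind the negative statements is present in every compact symplectic manifold of real dimension at least eight: for a generic compatible $J$, there are smooth strictly positive closed currents that are not limits of $J$-holomorphic cycles.
\end{abstract}

\tableofcontents

\section{Introduction}

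\subsection{Background and Motivation}

Let $J_0$ be the standard complex structure on $\bP^n$. In \cite{Z}, Zinger determines which genus-one stable maps to $\bP^n$ are limits of maps from smooth domains. He also shows that, in each fixed degree, the resulting compact moduli space keeps its structure when $J_0$ is replaced by a $C^1$-close almost complex structure $J$. In particular, every elliptic curve in $\bP^n$ has a $J$-holomorphic curve nearby. The first of these results has been pursued in higher genera in \cite{Ni}, \cite{DoW}, and \cite{ES}, and the associated reduced invariants are defined in all genera in~\cite{Xu}.

The present paper concerns the second result. Its proof depends on the unobstructedness of smooth curves of genus zero and one. In higher genera, the spaces of smooth projective curves can have components of excess dimension and arbitrary singularities \cite{Va}, while for a generic $J$ the spaces of simple curves have the expected dimension. An obstructed curve therefore need not have a $J$-holomorphic curve of the same degree and genus nearby.

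It may still be followed closely by $J$-holomorphic curves of much higher degree and genus, which wrap around it many times and spend a small fraction of their area elsewhere. Such sequences lie outside of Gromov's compactness theorem. After division by the area, they converge in Sullivan's compact space of positive closed currents \cite{Su}. This leads to two questions.
\begin{enumerate}
\item[(Q1)] Which holomorphic curves survive, as normalized currents, all small deformations of the almost complex structure?
\item[(Q2)] Is Sullivan's compactification sharp? In other words, is every positive closed current a limit of positive combinations of $J$-holomorphic curves?
\end{enumerate}
The second question is an almost complex version of the approximation problem studied by Demailly in \cite{De}.

We find that the answer to (Q1) for $\bP^n$ changes completely between $n=3$ and $n=4$. For curves with semistable normal bundles, it is decided by the sign of the virtual dimension alone. The answer to (Q2) is negative for a generic compatible $J$ on every compact symplectic manifold of dimension at least eight.

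Three problems are not resolved here. We do not describe the closure of the space of smooth curves of a fixed genus $g\ge2$. For $n\ge4$, our necessary and sufficient conditions in (Q1) differ if the normal bundle is unstable. Finally, we do not settle (Q2) in dimension six.

\subsection{Main Theorems}

Let $(X,\om)$ be a compact symplectic $2n$-manifold and $\cJ(X,\om)$ be the space of smooth $\om$-tame almost complex structures. By a {\tt $J$-curve} we mean a nonconstant $J$-holomorphic map $u\colon\Si\lra X$ from a smooth closed connected Riemann surface. We write $g(u)$ for the genus of $\Si$, and $\om(u)$ and $c_1(u)$ for the values of $\om$ and $c_1(TX)$ on $u_*[\Si]$. The complex virtual dimension and the {\tt normalized current} of $u$ are
$$\vd(u)=c_1(u)+(n-3)\big(1-g(u)\big),\qquad
T_u(\al)=\frac1{\om(u)}\int_\Si u^*\al .$$
The current $T_u$ depends only on the image of $u$. We compare currents using
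$$\dist(T,T')=\sup\big\{|T(\al)-T'(\al)|\colon\ \al\in\Omega^2(X),\ \|\al\|_{C^1}\le1\big\}.$$

\begin{dfn}
A $J$-curve $f$ is {\tt persistent} if for every $\ep>0$ there exists $\de>0$ such that every $J'\in\cJ(X,\om)$ with $\|J'-J\|_{C^1}<\de$ admits a $J'$-curve $u$ with $\dist(T_u,T_f)<\ep$.
\end{dfn}

\begin{thm}\label{Pn_thm}
Let $\om$ be the Fubini--Study form on $\bP^n$.
\begin{enumerate}
\item[(a)] Suppose $n=2,3$. For every $\ep>0$, there exists $\de>0$ with the following property. If $\|J-J_0\|_{C^1}<\de$ and $f$ is a $J_0$-curve of any degree and genus, then $\dist(T_u,T_f)<\ep$ for some $J$-curve $u$.
\item[(b)] Suppose $n\ge4$. The currents of the persistent $J_0$-curves form a nowhere dense subset of the metric space of the currents of all $J_0$-curves.
\end{enumerate}
\end{thm}

If $f\colon\Si\lra X$ is a holomorphic immersion into a complex manifold, let $N_f=f^*TX/T\Si$ be its normal bundle. We call $f$ {\tt unobstructed} if $H^1(\Si;N_f)=0$. The smallest slope of a nonzero quotient bundle of a vector bundle $E$ is denoted by $\mu_{\min}(E)$.

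\begin{thm}\label{crit_thm}
Suppose $n\ge3$.
\begin{enumerate}
\item[(a)] If $J\in\cJ(X,\om)$ and $f$ is a simple persistent $J$-curve, then $\vd(f)\ge0$.
\item[(b)] If $(X,J)$ is a rationally connected projective manifold and $f$ is an immersed $J$-curve with $\mu_{\min}(N_f)\ge g(f)-1$, then $f$ is persistent.
\end{enumerate}
In particular, a simple immersed curve with semistable normal bundle in a rationally connected projective manifold is persistent if and only if its virtual dimension is nonnegative.
\end{thm}

The last statement follows from the first two, because $\vd(f)=\chi(N_f)$.

We turn to (Q2). A current $T$ on two-forms is {\tt positive} if $T(\al)\ge0$ whenever $\al(v,Jv)\ge0$ for all $v\in TX$. Let $\cP(J)$ be the set of positive closed currents $T$ with $T(\om)=1$, and let
$$\cP^0(J)\subset\cP(J)$$
be the closed convex hull of the currents of all $J$-curves. A real $(n-1,n-1)$-form $\Th$ is {\tt strictly positive} if $\al\wedge\Th>0$ for every nonzero semipositive $(1,1)$-form $\al$ at every point of~$X$. If $\Th$ is also closed, it determines an element of $\cP(J)$ by
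$$T_\Th(\al)=\int_X\al\wedge\Th\Big/\!\int_X\om\wedge\Th .$$

We call $J$ {\tt admissible} if $\vd(u)\ge0$ for every simple $J$-curve $u$. By transversality for simple curves, the admissible structures are residual, and thus dense, in the $C^\infty$-topology. This holds among tame structures and among compatible ones; see Chapter~4 of~\cite{We}.

\begin{thm}\label{current_thm}
Suppose $n\ge4$ and $J\in\cJ(X,\om)$ is admissible. Every smooth closed strictly positive $(n-1,n-1)$-form $\Th$ is an $L^1$-limit of smooth closed strictly positive $(n-1,n-1)$-forms $\Th'$, cohomologous to $\Th$, such that $T_{\Th'}\notin\cP^0(J)$.
\end{thm}

If $J$ is compatible with $\om$, this theorem applies to $\Th=\om^{n-1}$, and so $\cP^0(J)\ne\cP(J)$.

\subsection{Some Geometric Implications}

Let $B\subset\bP^n$, with $n\ge3$, be a smooth complete intersection of $n-1$ hypersurfaces of degree~$k$. Its normal bundle $\cO_B(k)^{\oplus(n-1)}$ is semistable, and its canonical bundle is $\cO_B((n-1)k-n-1)$. By Theorem~\ref{crit_thm},
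$$B\ \hbox{is persistent}\qquad\Longleftrightarrow\qquad (n-3)k\le n+1 .$$
For example, the intersections of three quintics in $\bP^4$ form a family of dimension $369$ and virtual dimension zero. Every smooth member of this family is persistent. No smooth intersection of three sextics is.

The proof of Theorem~\ref{Pn_thm} also gives a purely algebraic statement.

\begin{crl}\label{alg_crl}
For every irreducible curve $B\subset\bP^3$, there exist smooth connected curves $C_r\subset\bP^3$ such that
$$H^1(C_r;N_{C_r})=0\qquad\hbox{and}\qquad \frac{[C_r]}{\deg C_r}\lra\frac{[B]}{\deg B}$$
as currents. The corresponding statement for $\bP^n$ is false for every $n\ge4$.
\end{crl}

The dual form of Theorem~\ref{current_thm} says that closed curves do not detect tameness.

\begin{crl}\label{tame_crl}
If $n\ge4$ and $J$ is admissible and $\om$-compatible, there exists a smooth, not necessarily closed, two-form $\al$ with $T_u(\al)\ge1$ for every $J$-curve $u$ such that no form $\al+d\xi$ is nonnegative on all $J$-complex lines.
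\end{crl}

The negative statements come from a lower bound on the genus of a curve that is linear in its current; see Section~\ref{genus_sec}. This bound belongs to Ahlfors's theory of covering surfaces. Its closest predecessors are Duval's theorem that an algebraic curve charged by an Ahlfors current has genus at most one \cite{Du} and de Th\'elin's laminarity theorem for curves with genus bounded by a multiple of the area \cite{dT}.

For the positive statements, we alter a curve in three steps, each of which has an arbitrarily small effect on the normalized current. A displaced branched cover balances the normal bundle of a space curve. An unramified cover then makes the obstruction space small compared to the degree, by the method of DeGeorge and Wallach \cite{DeW}. What remains of the obstruction space is removed by attaching rational curves, as in \cite{HH} and~\cite{GHS}. The last two steps are carried out in Section~\ref{unobs_sec} and the first in Section~\ref{Pn_sec}. Theorem~\ref{current_thm} is proved in Section~\ref{current_sec}.

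\section{Preliminaries}

\subsection{Notation: Curves and Currents}

For a real number $a$, let $a^+=\max(a,0)$. Every $J$-curve is a branched cover of a simple one, which has the same normalized current. A simple $J$-curve is an injective immersion outside of a finite set; see Chapter~2 and Appendix~E of~\cite{McSa}.

If $J$ ranges over a sufficiently small $C^0$-neighborhood of a tame structure, the elements of $\cP(J)$ are measures of uniformly bounded mass. On such a set of currents, $\dist$ induces the weak topology. Convergence in $\dist$ then implies convergence on every continuous two-form. Each set $\cP(J)$ is compact.

By the triangle inequality, a $J$-curve whose current is a limit of currents of persistent $J$-curves is itself persistent.

\subsection{Unobstructed Immersions}

\begin{lmm}\label{ift_lmm}
If $J$ is integrable, every unobstructed immersed $J$-curve $f\colon\Si\lra X$ is persistent.
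\end{lmm}

\begin{proof}
Fix $p>2$ and a finite-dimensional family of complex structures $j$ on $\Si$ whose tangent space at the given structure maps onto $H^1(\Si;T\Si)$. Consider the equation $\bar\partial_{J',j}u=0$ for pairs $(j,u)$ with $u$ of class $L^p_1$. For $J'=J$, the cokernel of its linearization at $f$ is
$$H^1(\Si;f^*TX)\big/df\big(H^1(\Si;T\Si)\big)=H^1(\Si;N_f)=0 .$$
The equation and its linearization depend continuously on $J'$ in the $C^1$-topology. By the Implicit Function Theorem, there are solutions $u$ converging to $f$ in $L^p_1$ as $J'\lra J$. They are smooth, and their currents converge to $T_f$.
\end{proof}

\section{A Genus Estimate for Currents}\label{genus_sec}

\subsection{Maps to a Hyperbolic Surface}

Let $B$ be a closed connected oriented surface with a metric of curvature $-1$ and area form~$\mu$. Denote by $s$ the length of its shortest noncontractible loop and put $C_B=2+3\pi/s$. The next lemma combines Kneser's inequality with the straightening of simplices; see \cite{Kn} and~\cite{Gr}.

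\begin{lmm}\label{ahlfors_lmm}
Suppose $S$ is a compact subsurface, possibly disconnected, of a closed connected oriented surface of genus $g$. If $v\colon S\lra B$ is smooth and $\ell$ is the length of $v|_{\partial S}$, then
$$\int_Sv^*\mu\le4\pi(g-1)^++C_B\,\ell .$$
\end{lmm}

\begin{proof}
On the upper half-plane, $\mu$ is the differential of the unit one-form $dx/y$. Thus, we can cap off each boundary circle on which $v$ is null-homotopic, changing the integral by at most the length of its image. The remaining boundary circles number at most $\ell/s$. Let $S_j$ be the components of the capped surface. Suppose $S_j$ has genus $g_j$ and $k_j$ boundary circles, whose images have total length $\ell_j$.

If $k_j=0$, Kneser's inequality $|\deg v|_{S_j}|\,(g(B)-1)\le(g_j-1)^+$ gives
$$\int_{S_j}v^*\mu\le4\pi(g_j-1)^+ .$$
If $k_j>0$, then $S_j$ is not a disk. It can be cut into $4g_j-4+3k_j$ triangles, with one vertex on each boundary circle and no other vertices. For an oriented edge $e$, lift $v|_e$ to the upper half-plane. Let $a(e)$ be the signed area enclosed by this lift and the geodesic joining its endpoints. This number is independent of the lift and changes sign with the orientation of $e$. Its absolute value is at most twice the length of $v|_e$.

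The integral of $v^*\mu$ over a triangle is the signed area of a geodesic triangle, which is at most $\pi$, plus the sum of $a(e)$ over its sides. The contributions of the interior edges cancel. Therefore,
$$\int_{S_j}v^*\mu\le\pi(4g_j-4+3k_j)+2\ell_j .$$
Since $\sum g_j\le g$, we have $\sum(g_j-1)^+\le(g-1)^+$. The claim follows by summing over $j$.
\end{proof}

\begin{crl}\label{form_crl}
Let $U$ be an open subset of an almost complex manifold $(X,J)$, with a Riemannian metric and a two-form $\be$ such that the area form of every $J$-complex line in $TU$ is at most $2\be$. Suppose $P\colon U\lra B$ is smooth and $\chi\colon U\lra[0,1]$ is smooth and compactly supported. Then the continuous two-form
\begin{equation}\label{al_e}
\al=\chi\,P^*\mu-2C_B\,|d\chi|\,|dP|\,\be,
\end{equation}
extended by zero over $X$, satisfies
$$\int_\Si u^*\al\le4\pi\big(g(u)-1\big)^+$$
for every $J$-curve $u\colon\Si\lra X$. Here $|dP|$ is the operator norm.
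\end{crl}

\begin{proof}
For almost every $t\in(0,1)$, the set $S_t=\{\chi\circ u\ge t\}$ is a compact subsurface of~$\Si$. Let $\ell(t)$ be the length of $P\circ u|_{\partial S_t}$. By Lemma~\ref{ahlfors_lmm},
$$\int_\Si u^*(\chi P^*\mu)=\int_0^1\!\!\int_{S_t}(P\circ u)^*\mu\,dt\le4\pi\big(g(u)-1\big)^++C_B\int_0^1\ell(t)\,dt .$$
We apply the coarea formula for the metric induced by $u$ away from its finitely many critical points. It bounds the last integral by the integral of $|d\chi|\,|dP|$ with respect to the induced area form, which is at most $2u^*\be$.
\end{proof}

\subsection{Proof of Theorem~\ref{crit_thm}(a)}

\begin{prp}\label{lsc_prp}
Suppose $J_r\in\cJ(X,\om)$ converge to $J\in\cJ(X,\om)$ in the $C^0$-topology and $u_r$ is a $J_r$-curve. If $T_{u_r}\lra T_f$ for a simple $J$-curve $f$, then
$$\liminf_{r\lra\infty}\frac{(g(u_r)-1)^+}{\om(u_r)}\ge\frac{(g(f)-1)^+}{\om(f)} .$$
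\end{prp}

\begin{proof}
We can assume that $g(f)\ge2$. Let $B$ be the domain of $f$ with its hyperbolic metric. Give $X$ the metric $\frac12(\om(v,Jw)+\om(w,Jv))$. The map $f$ is then conformal, with induced area form $f^*\om$. For all large $r$, Corollary~\ref{form_crl} applies to $J_r$ with $\be=\om$.

Choose a finite set $Z\subset B$ such that $f$ properly embeds $B-Z$ in $X-f(Z)$. Let $U$ be a tubular neighborhood of $f(B-Z)$ in $X-f(Z)$ and $P\colon U\lra B-Z$ be the normal projection. Given $\ep>0$, cutting off on small disks around $Z$ produces a compactly supported smooth function $\chi_0\colon B-Z\lra[0,1]$ with
$$\int_B(1-\chi_0)\,\mu+2C_B\int_B|d\chi_0|\,\mu<\ep .$$
Let $\chi\colon U\lra[0,1]$ be a compactly supported smooth function that equals $\chi_0\circ P$ near $f(B-Z)$. Since $f$ is conformal,
$$f^*\big(|d\chi|\,|dP|\,\om\big)=|d\chi_0|\,\mu .$$
Thus, the form \eqref{al_e} satisfies $\int_Bf^*\al>4\pi(g(f)-1)-\ep$. By Corollary~\ref{form_crl},
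$$4\pi\liminf_{r\lra\infty}\frac{(g(u_r)-1)^+}{\om(u_r)}\ge\lim_{r\lra\infty}T_{u_r}(\al)=T_f(\al)>\frac{4\pi(g(f)-1)-\ep}{\om(f)} .$$
Since $\ep$ is arbitrary, the claim follows.
\end{proof}

Suppose now that $n\ge3$ and $f$ is simple and persistent. There are admissible structures $J_r\lra J$ and simple $J_r$-curves $u_r$ such that $T_{u_r}\lra T_f$. Evaluating these currents on a closed form representing $c_1(TX)$, we find that
$$c_1(u_r)/\om(u_r)\lra c_1(f)/\om(f).$$
Since $\vd(u_r)\ge0$,
\begin{equation}\label{index_e}
(n-3)\big(g(u_r)-1\big)^+\le c_1(u_r)+e_r,\qquad\hbox{where}\quad
e_r=\begin{cases}n-3,&\hbox{if}\ g(u_r)=0;\\0,&\hbox{if}\ g(u_r)>0.\end{cases}
\end{equation}
If $e_r/\om(u_r)\lra0$, we divide \eqref{index_e} by $\om(u_r)$ and apply Proposition~\ref{lsc_prp}. This gives $(n-3)(g(f)-1)^+\le c_1(f)$, and so $\vd(f)\ge0$.

Otherwise, a subsequence consists of spheres of bounded area. By Gromov's compactness theorem, a further subsequence converges to a genus-zero stable map. Its current is a multiple of $T_f$, and so each of its nonconstant components covers $f$. It follows that $g(f)=0$ and $c_1(u_r)=m\,c_1(f)$ for some integer $m\ge1$ and all large $r$ in the subsequence. By \eqref{index_e}, $m\,c_1(f)\ge3-n$. Since $3-n\le0$, this implies that $c_1(f)\ge3-n$, and so $\vd(f)\ge0$ in this case as well.\qed

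\section{Removal of Obstructions}\label{unobs_sec}

\subsection{Unramified Covers}

\begin{lmm}\label{cover_lmm}
Suppose $E$ is a holomorphic vector bundle over a closed connected Riemann surface $\Si$ of genus $g$ and $\mu_{\min}(E)\ge g-1$. For every $\ep>0$, there exists a finite connected unramified cover $\pi\colon\widetilde\Si\lra\Si$ such that
$$h^1(\widetilde\Si;\pi^*E)\le\ep\deg\pi .$$
\end{lmm}

\begin{proof}
If $g=0$, then $H^1(\Si;E)=0$. Suppose $g\ge1$. The bundle $E$ has a filtration by subbundles whose successive quotients $E_i$ are stable and of slope at least $g-1$. By Serre duality, it is enough to find a sequence of covers along which
$$h^0(\widetilde\Si;\pi^*F)\big/\deg\pi\lra0$$
for each of the bundles $F=E_i^*\otimes K_\Si$. Such a bundle is stable and of slope $\nu\le g-1$. By the Narasimhan--Seshadri theorem, in the form given in \cite{Do}, it has a Hermitian metric whose curvature is a constant multiple of the identity times any chosen area form on~$\Si$.

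If $g=1$, this curvature is nonpositive. Every holomorphic section of $\pi^*F$ is then parallel, and $h^0(\pi^*F)\le\rk F$. Any sequence of covers of increasing degree has the required property.

If $g\ge2$, we use the hyperbolic area form and put $a=\nu/(g-1)\le1$. The pullback of $F$ to the unit disk, by any uniformizing map, has a holomorphic trivialization in which
$$|\xi(z)|^2=|\xi(z)|_0^2\,(1-|z|^2)^a,$$
where $|\cdot|_0$ is the Euclidean norm. Indeed, dividing the metric by $(1-|z|^2)^a$ makes it flat; the normalization is fixed by the value $a=2$ for $K_\Si$.

Suppose the injectivity radius of $\widetilde\Si$ everywhere exceeds the hyperbolic radius of the disk $\{|z|<t\}$. Center the uniformizing map at a point $x\in\widetilde\Si$. If $\xi$ is a holomorphic section of $\pi^*F$, the function $|\xi|_0^2$ is subharmonic. Thus,
$$\|\xi\|_{L^2}^2\ge I(t)\,|\xi(x)|^2,\qquad\hbox{where}\quad I(t)=8\pi\int_0^t(1-\rho^2)^{a-2}\rho\,d\rho .$$
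If $\{\xi_j\}$ is an orthonormal basis for $H^0(\pi^*F)$, it follows that $\sum_j|\xi_j(x)|^2\le\rk F/I(t)$. Integrating over $\widetilde\Si$, we obtain
$$\frac{h^0(\pi^*F)}{\deg\pi}\le\frac{\textnormal{Area}(\Si)\,\rk F}{I(t)} .$$
Since $a\le1$, $I(t)\lra\infty$ as $t\lra1$. The group $\pi_1(\Si)$ is residually finite, and so $\Si$ has finite normal covers of arbitrarily large injectivity radius. These covers have the required property.
\end{proof}

\subsection{Attaching Rational Curves}

Let $X$ be a rationally connected projective manifold of dimension $n\ge3$ and $x_0\in X$. There is an embedded rational curve through $x_0$ on which $TX$ is ample; see Theorem~IV.3.9 in~\cite{Ko}. Let $\cR$ be the family of its small deformations, and denote their common $\om$-area by $A_\cR$. On each $R\in\cR$, we have $H^1(R;TX|_R\otimes\cO_R(-2))=0$. The tangent lines to the members of $\cR$ therefore form an open subset $W\subset\bP(TX)$, which meets the fiber over~$x_0$.

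We use the following facts from Section~2 of~\cite{GHS}. Let $F\colon C\lra X$ be a holomorphic map from a nodal curve which is an embedding near each point of $C$. Its normal bundle $N_F$ is the dual of the kernel of $F^*\Omega_X\lra\Omega_C$.
\begin{enumerate}
\item[(N1)] If $H^1(C;N_F)=0$, the deformation space of $F$ is smooth, with tangent space $H^0(C;N_F)$.
\item[(N2)] Let $\Si\subset C$ be a smooth component. The sections of $N_F|_\Si$ are the meromorphic sections of $N_{F|_\Si}$ that have at most a simple pole at each node, in the direction of the other branch, and no other poles.
\item[(N3)] A first-order deformation smooths a node on $\Si$ if and only if its restriction to $\Si$ has a pole there.
\end{enumerate}

\begin{lmm}\label{comb_lmm}
Let $f\colon\Si\lra X$ be an immersed holomorphic curve through $x_0$ and $h\ge h^1(\Si;N_f)$ be an integer. There are $R_1,\ldots,R_{2h}\in\cR$, attached to $\Si$ at distinct points, such that the resulting map
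$$F\colon C=\Si\cup R_1\cup\ldots\cup R_{2h}\lra X$$
has a smooth deformation space, and a general small deformation of $F$ is an unobstructed immersion of a smooth connected curve.
\end{lmm}

\begin{proof}
Consider the pairs $(p,\ell)$, where $p\in\Si$ and $\ell\in W$ is a line in $T_{f(p)}X$ different from the image of $df|_p$. They form a nonempty open subset of $\bP(f^*TX)$. A nonzero holomorphic section of $N_f^*\otimes K_\Si$ cannot annihilate $\ell$ at $p$ for all pairs in a nonempty open set. Thus, every nonzero space of such sections is cut down by one dimension by a general pair.

Since $h^0(N_f^*\otimes K_\Si)\le h$, we can choose pairs $(p_i,\ell_i)$, for $i=1,\ldots,2h$, with distinct points $p_i$ and with the following property. No nonzero section annihilates all of the first $h$ lines, and none annihilates all of the last $h$ lines. We attach at $p_i$ a curve $R_i\in\cR$ tangent to~$\ell_i$.

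For $I\subset\{1,\ldots,2h\}$, let $N^I$ be the sheaf of sections of $N_f$ with at most a simple pole at $p_i$, in the direction $\ell_i$, for each $i\in I$. By Serre duality, $H^1(N^I)^*$ is the space of sections of $N_f^*\otimes K_\Si$ annihilating $\ell_i$ for all $i\in I$. Therefore,
\begin{equation}\label{vanish_e}
H^1(\Si;N^I)=0\qquad\hbox{if}\quad|I|\ge2h-1 .
\end{equation}
By (N2), $N_F|_\Si=N^{\{1,\ldots,2h\}}$, and $N_F|_{R_i}$ contains the ample bundle $N_{R_i}$ with a torsion quotient. In the exact sequence
\begin{equation}\label{ses_e}
0\lra\bigoplus_iN_F|_{R_i}(-p_i)\lra N_F\lra N_F|_\Si\lra0,
\end{equation}
both outer terms thus have vanishing $H^1$. It follows that $H^1(C;N_F)=0$ and that every section of $N_F|_\Si$ extends over $C$.

By \eqref{vanish_e} with $I$ the complement of $\{i\}$, some section of $N_F|_\Si$ has a pole at $p_i$. By (N1) and (N3), a general small deformation of $F$ smooths all nodes. Being a local embedding and the vanishing of $H^1$ of the normal bundle are open conditions.
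\end{proof}

\subsection{Proof of Theorem~\ref{crit_thm}(b)}

By Lemma~\ref{ift_lmm}, it is sufficient to prove the following statement.

\begin{prp}\label{approx_prp}
Let $f\colon\Si\lra X$ be an immersed holomorphic curve in a rationally connected projective manifold of dimension at least three. If $\mu_{\min}(N_f)\ge g(f)-1$, then $T_f$ is a limit of currents of unobstructed immersions.
\end{prp}

\begin{proof}
Fix $x_0\in f(\Si)$ and a family $\cR$ as above. Given $\ep>0$, let $\pi$ be the cover provided by Lemma~\ref{cover_lmm} for $E=N_f$, and let $m$ be its degree. Since $\pi$ is unramified, $f\circ\pi$ is an immersion with normal bundle $\pi^*N_f$. We apply Lemma~\ref{comb_lmm} to it, with $h=h^1(\pi^*N_f)\le\ep m$. The currents of the resulting unobstructed immersions converge to
$$\frac{m\,\om(f)\,T_f+[R_1]+\ldots+[R_{2h}]}{m\,\om(f)+2hA_\cR} .$$
The family $\cR$ does not depend on $\pi$. Thus, this current lies within $C\ep$ of $T_f$, with $C$ independent of $\ep$.
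\end{proof}

\section{Proof of Theorem~\ref{Pn_thm}}\label{Pn_sec}

\subsection{Displaced Branched Covers}

Let $f=[s_0,\ldots,s_n]\colon\Si\lra\bP^n$ be a holomorphic curve of genus $g$ and degree $d$, where $n\ge2$ and the $s_i$ are sections of $L=f^*\cO(1)$. Choose the coordinates so that the point $o=[0,\ldots,0,1]$ is not on the curve. The projection from $o$ gives a nonconstant map
$$\phi=[s_0,\ldots,s_{n-1}]\colon\Si\lra\bP^{n-1},\qquad \phi^*\cO(1)=L .$$
For $k\ge1$ and a section $\si$ of $L^k$ with simple zeros, let
$$\pi\colon\Si_\si=\big\{(x,y)\colon x\in\Si,\ y\in L_x,\ y^k=\si(x)\big\}\lra\Si .$$
This is a smooth cover of degree $k$, totally ramified over the $kd$ zeros of $\si$, and so it is connected. By the Riemann--Hurwitz formula, its genus $g'$ satisfies
\begin{equation}\label{RH_e}
g'-1=k\,e_k,\qquad\hbox{where}\quad e_k=g-1+\frac{(k-1)d}2 .
\end{equation}
For $t\in\C^*$, we define
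$$f_t\colon\Si_\si\lra\bP^n,\qquad f_t(x,y)=\big[s_0(x),\ldots,s_{n-1}(x),\,s_n(x)+ty\big].$$
This map has degree $kd$ and converges smoothly to $f\circ\pi$ as $t\lra0$. In particular, $T_{f_t}\lra T_f$.

\begin{lmm}\label{imm_lmm}
If $k\ge2$ and $\si$ vanishes at all critical points of $\phi$, then $f_t$ is an immersion. If $\phi$ is simple, so is $f_t$.
\end{lmm}

\begin{proof}
Away from the zeros of $\si$, the projection $\phi\circ\pi$ of $f_t$ is an immersion. Over a zero of $\si$, $y$ is a local coordinate on $\Si_\si$ and $d\pi=0$. The term $ty$ then makes $df_t$ nonzero. For the second claim, note that $f_t(x,y)$ determines $\phi(x)$. If $\phi$ is simple, this determines $x$, apart from finitely many exceptions, and then $y$.
\end{proof}

For $k$ sufficiently large, $L^k$ has a section with simple zeros that vanishes on any given finite set. Thus, the current of every holomorphic curve in $\bP^n$ is a limit of currents of immersions. The next lemma is where the dimension three is essential.

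\begin{lmm}\label{balance_lmm}
If $n=3$ and $f$ is an immersion, then $o$, $k$, and $\si$ can be chosen so that $f_t$ is an immersion and $\mu_{\min}(N_{f_t})\ge g'-1$ for all $t\in\C^*$.
\end{lmm}

\begin{proof}
The tangent lines to $f$ sweep out a variety of dimension at most two. We choose $o$ outside of it. Then $\phi$ is an immersion into $\bP^2$, and its normal line bundle has degree
$$q=3d+2g-2\ge g-1=e_1 .$$
Let $k$ be the largest integer such that $e_k\le q$. Then
\begin{equation}\label{choice_e}
e_k\le q<e_k+d/2 .
\end{equation}
Since $L$ is globally generated, $L^k$ has a section $\si$ with simple zeros. The map $f_t$ is an immersion: by Lemma~\ref{imm_lmm} if $k\ge2$, and because its projection $\phi$ is one if $k=1$.

The projection $\bP^3-\{o\}\lra\bP^2$ is a submersion and takes $f_t$ to $\phi\circ\pi$. Its differential induces an exact sequence of vector bundles
$$0\lra M\lra N_{f_t}\lra\pi^*N_\phi\lra0,$$
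where $M$ is a line bundle. Since $\deg N_{f_t}=4kd+2g'-2$, \eqref{RH_e} and \eqref{choice_e} give
$$\deg\pi^*N_\phi=kq\ge g'-1,\qquad \deg M=k(4d+2e_k-q)\ge g'-1 .$$
An extension of two line bundles of degrees at least $g'-1$ has no quotient of a smaller slope.
\end{proof}

\subsection{The Two Ranges of Dimensions}

Suppose $n=2,3$. We first observe that the currents of unobstructed immersions are dense among the currents of all holomorphic curves. By Lemma~\ref{imm_lmm}, the currents of immersions are dense. If $n=2$, every immersion is unobstructed, because its normal line bundle has degree $3d+2g-2>2g-2$. If $n=3$, we apply Lemma~\ref{balance_lmm} and then Proposition~\ref{approx_prp}.

The closure of the set of currents of holomorphic curves is compact. Given $\ep>0$, it is thus covered by finitely many balls of radius $\ep/2$ centered at currents of unobstructed immersions. Lemma~\ref{ift_lmm} provides a number $\de>0$ for each of these immersions and for the tolerance $\ep/2$. The smallest of these numbers satisfies the requirement of Theorem~\ref{Pn_thm}(a).

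Suppose $n\ge4$ and $f$ is a simple holomorphic curve. For a general point $o$, the projection $\phi$ is simple. By Lemma~\ref{imm_lmm}, so is $f_t$. By \eqref{RH_e},
$$\vd(f_t)=k\big((n+1)d-(n-3)e_k\big),$$
which is negative for $k$ sufficiently large. By Theorem~\ref{crit_thm}(a), $f_t$ is then not persistent. Since $T_{f_t}\lra T_f$, the currents of non-persistent curves are dense. The currents of persistent curves form a relatively closed subset. This proves Theorem~\ref{Pn_thm}(b).\qed

\subsection{Proof of Corollary~\ref{alg_crl}}

The last claim follows from Lemma~\ref{ift_lmm} and Theorem~\ref{Pn_thm}(b). For the first, we take $\cR$ to be the family of all lines in $\bP^3$. In the proof of Proposition~\ref{approx_prp}, we need at least one line and only $o(m)$ lines in total. This can be arranged if the domain has positive genus, since it then has covers of arbitrarily large degree $m$. The genus is positive if $k$ is taken large in the first application of Lemma~\ref{imm_lmm}.

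A general attached line occurs in the cycle $F_*[C]$ with multiplicity one. This cycle is therefore not a limit of cycles divisible by an integer greater than one, and the small deformations of $F$ are simple. Thus, $[B]/\deg B$ is a limit of currents of simple unobstructed immersions $f$ whose degrees tend to infinity.

Fix such a map $f$. It has finitely many pairs of points $x\ne y$ with $f(x)=f(y)$, and $h^1(N_f(-x-y))\le4$ for each of them. We apply Lemma~\ref{comb_lmm} once more, with $h=4$ and general lines. These lines are disjoint, and each meets the image of $f$ only at its attaching point. The argument for \eqref{vanish_e} and \eqref{ses_e}, with $N_f(-x-y)$ in place of $N_f$, gives $H^1(N_F(-x-y))=0$ for all of the above pairs.

It follows that the two-point evaluation map, on the space of deformations of $F$ with two marked points, is a submersion to $\bP^3\times\bP^3$ at $(F,x,y)$. The preimage of the diagonal has complex codimension three, while the marked points contribute only two dimensions. A general small deformation thus has no double point near $(x,y)$. Since $F$ is a local embedding with no other double points, a general small deformation is an embedding. The eight additional lines do not affect the limit of the normalized currents.\qed

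\section{Proof of Theorem~\ref{current_thm}}\label{current_sec}

Since $J$ is tame, there is a constant $\kappa>0$ such that $|c_1(u)|\le\kappa\,\om(u)$ for all $J$-curves $u$. If $J$ is admissible and $n\ge4$, then
\begin{equation}\label{linear_e}
\big(g(u)-1\big)^+\le\kappa\,\om(u)
\end{equation}
for every simple $J$-curve $u$. We will insert into $\Th$, on a small ball, a periodic pattern that no curves satisfying \eqref{linear_e} can reproduce.

\subsection{A Periodic Model}

Let $\be$ be the standard K\"ahler form on $\C^n$ and on the abelian variety $A=\C^n/\Z[i]^n$. Let $B\subset A$ be a smooth complete intersection of $n-1$ very ample divisors of class $3[\be]$. It is connected and of genus at least two; we give it the hyperbolic metric.

Choose a tubular neighborhood $U$ of $B$, a smooth retraction $p\colon U\lra B$, and a compactly supported smooth function $\chi\colon U\lra[0,1]$ equal to one near $B$. Put
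$$\al_0=\chi\,p^*\mu-2C_B\,|d\chi|\,|dp|\,\be .$$
The integral of $\al_0$ over $B$ is positive. We smooth the current $3^{1-n}[B]$ by convolution on $A$ and then take a convex combination with $\be^{n-1}$, giving the latter a small weight. The result is a smooth closed strictly positive $(n-1,n-1)$-form $\Psi$ on $A$ such that
\begin{equation}\label{Psi_e}
\Psi=\be^{n-1}+d\ga\qquad\hbox{and}\qquad\int_A\al_0\wedge\Psi>0,
\end{equation}
for some smooth $(2n-3)$-form $\ga$.

If $\xi$ is a form or a function on $A$ and $\la>0$, we denote by $\xi^\la$ the form on $\C^n$ whose coefficients at $z$ are the coefficients of $\xi$ at $z/\la$. In particular, $d(\la\ga^\la)=\Psi^\la-\be^{n-1}$.

\subsection{Construction of the Forms}

Fix $x_0\in X$. Choose smooth coordinates $z\in\C^n$ centered at $x_0$ in which $J|_{x_0}$ is the standard complex structure and $\Th|_{x_0}=\be^{n-1}$. This is possible because a strictly positive $(n-1,n-1)$-form at a point is the $(n-1)$th power of a positive $(1,1)$-form. Let $\eta,\theta\colon\C^n\lra[0,1]$ be smooth functions supported in the open unit ball, such that $\theta\not\equiv0$ and $\eta=1$ near the support of $\theta$. For small $r>0$, put
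$$\la=r^{n+1},\qquad\eta_r(z)=\eta(z/r),\qquad\theta_r(z)=\theta(z/r),$$
and
\begin{equation}\label{Thr_e}
\Th_r=\Th+d\big(\la\,\eta_r\ga^\la\big)=\Th+\eta_r\big(\Psi^\la-\be^{n-1}\big)+\la\,d\eta_r\wedge\ga^\la .
\end{equation}
This form is closed, but it need not be of type $(n-1,n-1)$ with respect to $J$.

Let $\pi^-$ be the projection of real $(2n-2)$-forms onto their parts of types $(n,n-2)$ and $(n-2,n)$. The form $\pi^-\Th_r$ is supported in the ball $\{|z|<r\}$. On this ball, $J$ differs from the standard structure by $O(r)$ and has bounded derivatives. The form $\Psi^\la-\be^{n-1}$ is of type $(n-1,n-1)$ for the standard structure. By \eqref{Thr_e},
$$\|\pi^-\Th_r\|_{C^0}\le C(r+\la/r)\le C'r,\qquad
\|\pi^-\Th_r\|_{C^1}\le C(r/\la+1/r)\le C'r/\la .$$
Interpolating with the H\"older exponent $a=1/(2n+2)$, we obtain
\begin{equation}\label{holder_e}
\|\pi^-\Th_r\|_{C^a}\le Cr\la^{-a}=Cr^{1/2}.
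\end{equation}

\begin{lmm}\label{elliptic_lmm}
Let $Q=\pi^-\circ d$, acting on the real $(2n-3)$-forms on $X$. There is a constant $C$ such that every smooth form $e$ in the image of $Q$ equals $Q\zeta$ for a smooth form $\zeta$ with $\|\zeta\|_{C^{1,a}}\le C\|e\|_{C^a}$.
\end{lmm}

\begin{proof}
We first show that the symbol of $Q$ is surjective. The wedge product identifies the dual of the image of $\pi^-$ with the space of real two-forms $b$ such that $b(J\cdot,J\cdot)=-b$. Suppose $b\ne0$ annihilates the image of the symbol at a covector $\xi\ne0$. Then $b\wedge\xi=0$, and so $b=\xi\wedge\xi'$ for some covector $\xi'$. The plane spanned by $\xi$ and $\xi'$ is then preserved by $J$, which acts on it with determinant $-1$. This contradicts $J^2=-1$.

Thus, $QQ^*$ is elliptic and self-adjoint, with kernel $\ker Q^*$. The form $e$ is orthogonal to this kernel. If $G$ is the Green operator of $QQ^*$, then $\zeta=Q^*Ge$ solves the equation. The bound is the Schauder estimate.
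\end{proof}

By \eqref{Thr_e}, $\pi^-\Th_r=Q(\la\eta_r\ga^\la)$. Let $\zeta_r$ be the form given by Lemma~\ref{elliptic_lmm} for $e=\pi^-\Th_r$, and put
$$\Th_r'=\Th_r-d\zeta_r .$$
This form is smooth, closed, cohomologous to $\Th$, and of type $(n-1,n-1)$. By \eqref{Thr_e} and \eqref{holder_e},
\begin{equation}\label{Thpr_e}
\Th_r'=\begin{cases}
(1-\eta_r)\be^{n-1}+\eta_r\Psi^\la+O(r^{1/2}),&\hbox{on}\ \{|z|<r\};\\
\Th+O(r^{1/2}),&\hbox{elsewhere},
\end{cases}
\end{equation}
with uniform error terms. The values of the leading term on the first line lie in a fixed compact set of forms that are strictly positive for the standard complex structure. Thus, $\Th'_r$ is strictly positive for $J$ if $r$ is small. Furthermore, $\Th'_r\lra\Th$ in $L^1$ as $r\lra0$.

\subsection{Separation from Holomorphic Cycles}

We apply Corollary~\ref{form_crl} to the open set $\{|z|<r,\ z/\la\in U\}$, with the Euclidean metric, the form $\be$, the map $z\mapsto p(z/\la)$, and the cutoff function $\theta_r\chi^\la$. Its hypothesis holds if $r$ is small. Let $\al_r$ be the resulting form \eqref{al_e}. By Corollary~\ref{form_crl} and \eqref{linear_e}, $T_u(\al_r)\le4\pi\kappa$ for every simple $J$-curve $u$. Therefore,
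\begin{equation}\label{upper_e}
T(\al_r)\le4\pi\kappa\qquad\forall\ T\in\cP^0(J).
\end{equation}

On the other hand, $|d(\theta_r\chi^\la)|=\la^{-1}\theta_r|d\chi|^\la+O(1/r)$. It follows that
$$\la^2\al_r=\theta_r\,\al_0^\la+O(\la/r),$$
with all terms supported in the support of $\theta_r$. On this set, $\Th'_r=\Psi^\la+O(r^{1/2})$ by \eqref{Thpr_e}. The volume of $A$ is one and $\la/r\lra0$. Averaging the periodic form $(\al_0\wedge\Psi)^\la$ and using \eqref{Psi_e}, we find that
$$\lim_{r\lra0}\ \frac{\la^2}{r^{2n}}\int_X\al_r\wedge\Th'_r=\Big(\int_{\C^n}\theta\Big)\Big(\int_A\al_0\wedge\Psi\Big)>0 .$$
Since $\la^2/r^{2n}=r^2$ and $\int_X\om\wedge\Th'_r$ is independent of $r$,
\begin{equation}\label{lower_e}
T_{\Th'_r}(\al_r)\lra\infty\qquad\hbox{as}\quad r\lra0 .
\end{equation}
By \eqref{upper_e} and \eqref{lower_e}, $T_{\Th'_r}\notin\cP^0(J)$ for all small $r$. This proves Theorem~\ref{current_thm}.\qed

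\medskip

\noindent
{\it Proof of Corollary~\ref{tame_crl}.} Take $\Th=\om^{n-1}$ and fix a small $r$ such that $T_{\Th'_r}(\al_r)>4\pi\kappa+3$. Let $\al$ be a smooth form sufficiently $C^0$-close to $(4\pi\kappa+2)\om-\al_r$. By \eqref{upper_e}, $T_u(\al)\ge1$ for all $J$-curves $u$, while $T_{\Th'_r}(\al)<0$. The current $T_{\Th'_r}$ is positive and vanishes on exact forms. Thus, no form $\al+d\xi$ is nonnegative on all $J$-complex lines.\qed

\begin{thebibliography}{McSa}

\bibitem[De]{De} J.-P.~Demailly, {\it Courants positifs extr\'emaux et conjecture de Hodge}, Invent.~Math.~69 (1982), 347--374.

\bibitem[DeW]{DeW} D.~DeGeorge and N.~Wallach, {\it Limit Formulas for Multiplicities in $L^2(\Gamma\backslash G)$}, Ann.~of Math.~107 (1978), 133--150.

\bibitem[dT]{dT} H.~de Th\'elin, {\it Sur la laminarit\'e de certains courants}, math/0210474.

\bibitem[Do]{Do} S.~Donaldson, {\it A New Proof of a Theorem of Narasimhan and Seshadri}, J.~Diff.~Geom.~18 (1983), 269--277.

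\bibitem[DoW]{DoW} A.~Doan and T.~Walpuski, {\it Counting Embedded Curves in Symplectic 6-Manifolds}, Comment.~Math.~Helv.~98 (2023).

\bibitem[Du]{Du} J.~Duval, {\it Singularit\'es des courants d'Ahlfors}, math/0507406.

\bibitem[ES]{ES} T.~Ekholm and V.~Shende, {\it Ghost Bubble Censorship}, arXiv:2212.05835.

\bibitem[GHS]{GHS} T.~Graber, J.~Harris, and J.~Starr, {\it Families of Rationally Connected Varieties}, J.~Amer.~Math.~Soc.~16 (2003), 57--67.

\bibitem[Gr]{Gr} M.~Gromov, {\it Volume and Bounded Cohomology}, Publ.~Math.~IH\'ES 56 (1982), 5--99.

\bibitem[HH]{HH} R.~Hartshorne and A.~Hirschowitz, {\it Smoothing Algebraic Space Curves}, Lecture Notes in Math.~1124, 98--131, Springer, 1985.

\bibitem[Kn]{Kn} H.~Kneser, {\it Die kleinste Bedeckungszahl innerhalb einer Klasse von Fl\"achenabbildungen}, Math.~Ann.~103 (1930), 347--358.

\bibitem[Ko]{Ko} J.~Koll\'ar, {\it Rational Curves on Algebraic Varieties}, Springer, 1996.

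\bibitem[McSa]{McSa} D.~McDuff and D.~Salamon, {\it $J$-Holomorphic Curves and Symplectic Topology}, 2nd ed., Amer.~Math.~Soc., 2012.

\bibitem[Ni]{Ni} J.~Niu, Ph.D.~thesis on genus-two pseudo-holomorphic maps, Stony Brook University, 2016.

\bibitem[Su]{Su} D.~Sullivan, {\it Cycles for the Dynamical Study of Foliated Manifolds and Complex Manifolds}, Invent.~Math.~36 (1976), 225--255.

\bibitem[Va]{Va} R.~Vakil, {\it Murphy's Law in Algebraic Geometry: Badly-Behaved Deformation Spaces}, Invent.~Math.~164 (2006), 569--590.

\bibitem[We]{We} C.~Wendl, {\it Lectures on Holomorphic Curves in Symplectic and Contact Geometry}, arXiv:1011.1690.

\bibitem[Xu]{Xu} G.~Xu, {\it Reduced Gromov-Witten Invariants without Ghost Bubble Censorship}, arXiv:2604.13209.

\bibitem[Z]{Z} A.~Zinger, {\it A Sharp Compactness Theorem for Genus-One Pseudo-Holomorphic Maps}, Geom.~Topol.~13 (2009), 2427--2522.

\end{thebibliography}

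\end{document}
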